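\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sym}{\mathbb{S}^d}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\oO}{\overline{\Omega}}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{definition}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Def}{Definition}
\numberwithin{equation}{section}

\title[Dry friction in the Frenkel--Kontorova model]{On the emergence of dry friction in homogenization of the Frenkel--Kontorova model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We homogenize the overdamped Frenkel--Kontorova model on a large lattice domain under a slowly varying load of order one. The dimension is arbitrary, the medium is periodic or stationary ergodic, and a memory term such as a Caputo derivative is allowed. When the viscosity vanishes, at any rate, the solutions converge to the unique solution of an equation with dry friction. The friction law is in general not the classical one: the yield threshold depends on the whole Hessian of the displacement. For the sinusoidal substrate we prove this at every amplitude, and show that for large amplitudes the threshold is governed by the integer superharmonic matrices of the Abelian sandpile.
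\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$, $d\ge1$, be a bounded open set satisfying the exterior ball condition, let $\ep>0$ be a lattice spacing, and put $\Omega_\ep:=\Omega\cap\ep\Z^d$. This paper deals with the driven, overdamped Frenkel--Kontorova model
\begin{equation}\label{FK}
\left\{
\begin{array}{ll}
\displaystyle \mu_\ep\partial_tu^\ep+K[u^\ep]=\Delta_\ep u^\ep+g\Big(\frac{x}{\ep},\frac{u^\ep}{\ep^2}\Big)+f(x,t) & \text{in } \Omega_\ep\times(0,\infty),\\[2mm]
u^\ep=0 & \text{on } (\ep\Z^d\setminus\Omega)\times\R,\\[1mm]
u^\ep=u_0^\ep & \text{on } \Omega_\ep\times(-\infty,0].
\end{array}
\right.
\end{equation}
The elastic force and the memory term are
\[
\Delta_\ep u(x):=\sum_{e\in\Z^d,\,|e|=1}\frac{u(x+\ep e)-u(x)}{\ep^2},\qquad
K[u](x,t):=\int_0^\infty\big(u(x,t)-u(x,t-s)\big)\,\nu(ds).
\]
Fix $\Lambda>0$. Let $\cG$ be the set of all $g:\Z^d\times\R\to[-\Lambda,\Lambda]$ such that each $g(y,\cdot)$ is $1$-periodic and $\Lambda$-Lipschitz, with mean zero. Under pointwise convergence, $\cG$ is compact and metrizable. Our assumptions are the following.
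\begin{enumerate}
\item[(A1)] The substrate force $g$ is distributed according to a Borel probability measure $\PP$ on $\cG$ which is invariant and ergodic under the shifts $T_yg:=g(\cdot+y,\cdot)$, $y\in\Z^d$.
\item[(A2)] $\mu_\ep>0$, and $\mu_\ep\to\mu\in[0,\infty)$ as $\ep\to0$. The nonnegative measure $\nu$ on $(0,\infty)$ satisfies $\int\min\{s,1\}\,\nu(ds)<\infty$.
\item[(A3)] $f$ is bounded and uniformly continuous on $\oO\times[0,\infty)$. Moreover, $\max_{\Omega_\ep}|u_0^\ep-u_0|\to0$ for some $u_0\in C(\oO)$ vanishing on $\partial\Omega$.
\end{enumerate}
A deterministic $g$ which is periodic in $y$ satisfies (A1), with $\PP$ uniform on its orbit. In that case ``almost surely'' means ``for this $g$''. The main example is the classical model, with $g(y,r)=-A\sin2\pi r$ and $\nu=0$. The choice $\nu(ds)=\frac{\alpha}{\Gamma(1-\alpha)}s^{-1-\alpha}ds$ makes $K$ the Caputo derivative of order $\alpha\in(0,1)$.

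The Frenkel--Kontorova model is a basic description of dislocations, charge density waves and friction between solids (see \cite{BK}). The scaling in \eqref{FK} involves no tuning of material constants. Indeed, for $\nu=0$ the function $U(y,s):=\ep^{-2}u^\ep(\ep y,\mu_\ep\ep^2s)$ solves
\[
\partial_sU=\Delta_1U+g(y,U)+f(\ep y,\mu_\ep\ep^2s).
\]
This is the standard model on a domain of size $1/\ep$, with elastic, substrate and external forces of the same order. It is also a gradient flow of a \emph{wiggly energy}: the substrate contributes $O(\ep^2)$ to the energy density of $u^\ep$, but $O(1)$ to the force.

Since the work of Prandtl and Tomlinson, dry friction has been explained as the limit of viscous motion in a wiggly energy under slow loading, which here is the case $\mu=0$. This is a theorem for one degree of freedom \cite{Mi}. Our aim is to identify the limit for an elastically coupled medium, where pinning is a collective effect. The scalar theory suggests the law
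\begin{equation}\label{classical}
\Delta u+f\in\rho\,\mathrm{Sign}(\partial_tu)
\end{equation}
with a constant $\rho\ge0$. We shall see that a limit always exists, but that \eqref{classical} fails already for the classical model.

Formally, near a point where the limit has Hessian $M$, the rescaled solution should resemble a solution of
\begin{equation}\label{cell}
\partial_tU=\Delta_1U+g(y,U)+F\qquad\text{in }\Z^d\times\R
\end{equation}
which grows like $\frac12y\cdot My+\tau t$, up to an affine function of $y$. We call \eqref{cell} the \emph{cell problem}. In Section 3 we construct the force $F=R(M,\tau)$ needed to sustain this growth. The function $R$ is defined on $\Sym\times\R$, where $\Sym$ is the space of symmetric matrices, and depends only on $\PP$. It is upper semicontinuous, nonincreasing in $M$ and nondecreasing in $\tau$. Writing $R_*$ for its lower semicontinuous envelope, we define the \emph{yield thresholds}
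\[
c^+(M):=R(M,0),\qquad c^-(M):=R_*(M,0).
\]
They satisfy $c^-(M)\le-\tr M\le c^+(M)$. The effective problem is
\begin{equation}\label{eff}
\left\{
\begin{array}{ll}
G(D^2u,\partial_tu)+K[u]=f & \text{in } \Omega\times(0,\infty),\\
u=0 & \text{on } \partial\Omega\times\R,\\
u=u_0 & \text{on } \oO\times(-\infty,0],
\end{array}
\right.
\end{equation}
where
\[
G(M,a):=
\begin{cases}
R(M,\mu a) & \text{if } \mu>0,\\
c^+(M) & \text{if } \mu=0,\ a\ge0,\\
c^-(M) & \text{if } \mu=0,\ a<0.
\end{cases}
\]
For $\mu=0$ and $\nu=0$ this problem is rate-independent. It says that $f$ stays in the interval $[c^-(D^2u),c^+(D^2u)]$, and that $u$ moves only where $f$ is at an endpoint. We call $u_0$ \emph{stable} under a load $f_0\in C(\oO)$ if $c^-(D^2u_0)\le f_0\le c^+(D^2u_0)$ in $\Omega$ in the viscosity sense (see Definition \ref{def:visc}).

There are three main results. In the first two, the exceptional null set of $g$ does not depend on the other data.

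\begin{Th}\label{thm:main}
Assume (A1)--(A3). If $\mu=0$, assume also that $u_0$ is stable under $f(\cdot,0)$. Then \eqref{eff} has a unique viscosity solution $u$, and almost surely
\[
\lim_{\ep\to0}\ \max_{\Omega_\ep\times[0,T]}|u^\ep-u|=0\qquad\text{for every }T>0.
\]
\end{Th}

No relation between $\mu_\ep$ and $\ep$ is required. The next theorem describes the macroscopic shapes of all equilibria. In particular, the stability assumption is automatic if the lattice starts at rest.

\begin{Th}\label{thm:static}
Assume (A1). Almost surely, the following holds for all $f_0,u_0\in C(\oO)$ with $u_0=0$ on $\partial\Omega$. The function $u_0$ is stable under $f_0$ if and only if there are solutions of
\begin{equation}\label{equil}
\Delta_\ep w^\ep+g\Big(\frac x\ep,\frac{w^\ep}{\ep^2}\Big)+f_0=0\ \text{ in }\Omega_\ep,\qquad w^\ep=0\ \text{ on }\ep\Z^d\setminus\Omega,
\end{equation}
with $\max_{\Omega_\ep}|w^\ep-u_0|\to0$.
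\end{Th}

To state the last result, write $q_M(y):=\frac12y\cdot My$. Let $\mathcal{I}$ be the set of $M\in\Sym$ such that, for every $N<M$, there is $Z:\Z^d\to\Z$ with $\Delta_1Z\le0$ and $\inf(Z-q_N)>-\infty$.

\begin{Th}\label{thm:sine}
Let $g(y,r)=-A\sin2\pi r$ with $A>0$, denote the yield thresholds by $c_A^\pm$, and set $\rho_A(M):=c_A^+(M)+\tr M$. Then $c_A^-(M)=-c_A^+(-M)$, and the following hold for all $M\in\Sym$.
\begin{enumerate}
\item[(a)] $\max\{0,A-2d\}\le\rho_A(M)\le A$. Moreover, $\rho_A(M)=A$ if and only if all entries of $M$ are integers.
\item[(b)] $\displaystyle\lim_{A\to\infty}\big(c_A^+(M)-A\big)=\max\{m\in\Z\mid M+m\,e_1\otimes e_1\in\mathcal{I}\}$.
\end{enumerate}
\end{Th}

Upward motion sets in when $\Delta u+f$ reaches $\rho_A(D^2u)$. By (a), this threshold is never a constant, and for $d\ge2$ it is not even a function of $\Delta u$. Up to a translation, $\mathcal I$ is the set which determines the scaling limit of the Abelian sandpile \cite{PS}. For $d=2$ it is a union of cones indexed by the circles of an Apollonian packing \cite{LPS}.

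We prove Theorem \ref{thm:main} by Evans' perturbed test function method \cite{E}. Two obstacles arise. First, a small smooth perturbation of a test function shifts the phase $u^\ep/\ep^2$ by many periods, so correctors cannot be added to test functions. As Pegden and Smart \cite{PS} did for the sandpile, we use the invariance of \eqref{cell} under adding affine functions with integer coefficients. Second, for $\mu=0$ the limit equation has no viscosity to give uniqueness, and we do not have continuity of $G$.

The key estimate is Lemma \ref{lem:S}(a). It bounds from below the probability that a solution of \eqref{cell} touches a paraboloid at a given site, uniformly as the velocity $\tau$ tends to zero. It implies that the static threshold is the limit of the sliding force, and that this threshold is strictly monotone in $M$. Counting contact points in this way goes back to \cite{CSW,AS}, and to \cite{BR} for random sandpiles. In the comparison principle, the dry friction is handled by ordering time derivatives, as in \cite{CDS}. The memory term is evaluated on the two solutions themselves at a common time, following Giga and Namba \cite{GN} and Mitake and Sato \cite[Lemma 5.2]{MS}.

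The study of gradient flows with wiggly energies goes back to Abeyaratne, Chu and James \cite{ACJ}. The scalar case is treated in \cite{ACJ,Mi,DFM} and planar systems in \cite{Me}. Mielke and Truskinovsky \cite{MT} obtained a rate-independent limit for a one-dimensional chain of bistable springs, which interact through their common stress. For interfaces with Laplacian coupling, pinning under a constant load was proved in \cite{DY,DDS}, and in \cite{CDS} for a model where dry friction is postulated at the microscopic level. Frenkel--Kontorova chains were homogenized by Forcadel, Imbert and Monneau \cite{FIM} in the hyperbolic scaling, where the limit is a first order Hamilton--Jacobi equation with no macroscopic elastic force. A diffusive limit with bounded slopes was obtained in \cite{ABM}. A connection between pinned charge density waves and sandpile automata is known in physics \cite{NM}. As far as we know, the convergence of \eqref{FK} was open even for $d=1$, $\nu=0$ and the sinusoidal substrate. Our proof uses the lattice structure in an essential way, and it gives no rate of convergence.

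\medskip
\noindent\textbf{Organization of the paper.}
Section 2 contains the notion of solution and some standard tools. The cell problem is studied in Section 3, and the comparison principle for \eqref{eff} in Section 4. Theorems \ref{thm:main} and \ref{thm:static} are proved in Section 5, and Theorem \ref{thm:sine} in Section 6.

\section{Preliminaries}

We write $N<M$ if $M-N$ is positive definite. Upper and lower semicontinuous envelopes of $G$ and $c^\pm$ are marked by upper and lower stars. We put $f(x,t):=f(x,0)$ for $t<0$, and extend $u_0$ by zero outside $\Omega$.

\begin{Def}\label{def:visc}
A bounded upper semicontinuous function $u$ on $\oO\times\R$ is a \emph{subsolution} in an open set $O\subset\Omega\times\R$ if
\[
G_*\big(D^2\varphi(z),\partial_t\varphi(z)\big)+K[u](z)\le f(z)
\]
whenever $\varphi\in C^2$ and $u-\varphi$ has a local maximum at $z\in O$. Here $D^2$ is the Hessian in $x$. \emph{Supersolutions} are bounded and lower semicontinuous, and satisfy the reverse inequality, with $G^*$, at local minima. A \emph{viscosity solution} of \eqref{eff} is a bounded continuous function which takes the prescribed data and is both a subsolution and a supersolution in $\Omega\times(0,\infty)$.

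The function $u_0$ is \emph{stable} under $f_0$ if, for all $\varphi\in C^2(\Omega)$, we have $c^-(D^2\varphi)\le f_0$ at local maxima of $u_0-\varphi$, and $c^+(D^2\varphi)\ge f_0$ at local minima.
\end{Def}

At a local maximum of $u-\varphi$, the integrand of $K[u](z)$ is at least $-C\min\{s,1\}$. Hence $K[u](z)$ is well defined in $(-\infty,\infty]$. For the Caputo derivative, this way of treating the memory term appears in \cite{GN} and \cite[Proposition 2.3]{MS}.

\begin{Prop}
Problem \eqref{FK} has a unique solution which is continuous in $t\in\R$ and $C^1$ on $[0,\infty)$.
\end{Prop}

\begin{proof}
For such functions, $K[u](x,t)=\int_0^tk(t-s)\partial_su(x,s)\,ds$, where $k(r):=\nu((r,\infty))$ is locally integrable on $[0,\infty)$. Thus \eqref{FK} is a finite Volterra system for $\partial_tu^\ep$ with a Lipschitz nonlinearity. On each $[0,T]$ it is solved by contraction in the norm $\max e^{-Lt}|\cdot|$ with $L$ large.
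\end{proof}

For functions on $\Z^d$ we write $\Delta$ in place of $\Delta_1$. Let $Q_n:=\{y\in\Z^d\mid|y|_\infty<n\}$ and $Q_\infty:=\Z^d$. Let $\partial Q_n$ be the set of sites outside $Q_n$ with a neighbor in $Q_n$, and put $\overline Q_n:=Q_n\cup\partial Q_n$. On a finite box, \eqref{cell} is a cooperative system of ODEs, so the comparison principle holds for it.

\begin{Lem}\label{lem:growth}
Let $v\ge0$ be a lattice function.
\begin{enumerate}
\item[(a)] If $y'$ is a neighbor of $y$, then $v(y')\le2d\,v(y)+\Delta v(y)$.
\item[(b)] If $|\Delta v|\le L$ in $\Z^d$ and $v(0)\le1$, then $v(y)\le C(1+|y|^2)$ with $C=C(d,L)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (a) is immediate. For (b), consider the lattice ball of radius $2|y|+2$ centered at the origin. There $v$ differs from the harmonic function with the same boundary values by at most $CL(1+|y|^2)$. That function is nonnegative. By Harnack's inequality \cite[Theorem 1.7.2]{L}, its value at $y$ is at most $C(d)$ times its value at $0$.
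\end{proof}

The next lemma is a standard discrete form of the Alexandrov estimate.

\begin{Lem}\label{lem:ABP}
Let $a,L>0$, and let $\Phi:\overline Q_n\to\R$ satisfy $\Delta\Phi\le L$ in $Q_n$ and
\begin{equation}\label{gap}
\min_{Q_n}\Phi\le\min_{\partial Q_n}\Phi-an^2.
\end{equation}
Then there are at least $(an/(dL))^d$ points $y\in Q_n$ at which some affine function touches $\Phi$ from below on $\overline Q_n$.
\end{Lem}

\begin{proof}
If $|p|_\infty<an/(2d)$, then $\Phi(y)-p\cdot y$ attains its minimum over $\overline Q_n$ in $Q_n$. These slopes fill a set of volume $(an/d)^d$. The slopes for which a given $y$ is a minimum point lie in a box with sides $\Phi(y+e_i)+\Phi(y-e_i)-2\Phi(y)$. If there is such a slope, these sides are nonnegative and their sum is at most $L$. So the box has volume at most $L^d$.
\end{proof}

\begin{Prop}[Ergodic theorem, \cite{AK}]\label{prop:erg}
Let $\phi$ be a bounded Borel function on $\cG$. Almost surely, for every cube $Q\subset\R^d$, the average of $\phi(T_yg)$ over $y\in\Z^d\cap\ep^{-1}Q$ converges to $\int\phi\,d\PP$ as $\ep\to0$.
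\end{Prop}

We call $g$ \emph{generic} if $|Q_n|^{-1}\sum_{y\in Q_n}\delta_{T_yg}$ converges weakly to $\PP$. Since $C(\cG)$ is separable, almost every $g$ is generic.

Finally, the substitution
\begin{equation}\label{sym}
g(y,r)\to-g(y,-r),\qquad (U,M,\tau,F)\to-(U,M,\tau,F)
\end{equation}
preserves (A1) and \eqref{cell}. Every statement about touching from below therefore has a counterpart about touching from above, and we prove only one of the two.

\section{Cell problem}

We work with equilibria and with monotone time-periodic sliding states. The latter are familiar for driven chains \cite{Mid,BM}.

\begin{Def}
Let $\tau,F\in\R$ and $n\in\mathbb{N}\cup\{\infty\}$. A \emph{$(\tau,F)$-wave} in $Q_n$ is a function $U:\overline Q_n\times\R\to\R$, of class $C^1$ in $t$, which solves \eqref{cell} in $Q_n\times\R$ and satisfies on $\overline Q_n\times\R$
\[
\begin{cases}
\tau\,\partial_tU\ge0\ \text{ and }\ U(y,t+1/\tau)=U(y,t)+1 & \text{if }\tau\ne0,\\
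\partial_tU=0 & \text{if }\tau=0.
\end{cases}
\]
\end{Def}

Set $B:=2\Lambda+4d$ and $\beta(\tau):=\Lambda\min\{1,B/|\tau|\}$, with $\beta(0):=\Lambda$.

\begin{Lem}\label{lem:wave}
Let $U$ be a $(\tau,F)$-wave in $Q_n$. For each $y\in\overline Q_n$, the function $t\mapsto U(y,t)-\tau t$ has oscillation at most $1$. If $\overline U(y)$ is its mean, then in $Q_n$
\[
|\Delta U-\tau+F|\le B,\qquad|\partial_tU-\tau|\le B,\qquad|\Delta\overline U-\tau+F|\le\beta(\tau).
\]
\end{Lem}

\begin{proof}
The case $\tau=0$ is clear, so let $\tau\neq0$. The bound on the oscillation follows from monotonicity and periodicity. It gives $|\Delta U-\Delta\overline U|\le4d$. Denote the mean over a period by $\langle\cdot\rangle$. Averaging \eqref{cell}, we get
\[
\Delta\overline U-\tau+F=-\langle g(y,U)\rangle.
\]
Hence $|\Delta U-\tau+F|\le\Lambda+4d$, and then $|\partial_tU-\tau|\le B$ by \eqref{cell}. Since $g(y,\cdot)$ has mean zero, $\langle g(y,U)\partial_tU\rangle=0$. Therefore
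\[
|\tau\langle g(y,U)\rangle|=|\langle g(y,U)(\tau-\partial_tU)\rangle|\le\Lambda B.\qedhere
\]
\end{proof}

\begin{Def}\label{def:E}
Let $E_n^\pm(M,\tau,F)$ be the set of $g\in\cG$ for which there are a $(\tau,F)$-wave $U$ in $Q_n$ and an affine function $\ell(y)$ such that $v:=\pm(U-\tau t-q_M-\ell)$ satisfies
\begin{equation}\label{touch}
v\ge0\ \text{ on }\overline Q_n\times\R,\qquad v(0,\cdot)\le1.
\end{equation}
We write $E^\pm:=E_\infty^\pm$ and
\[
\cS^\pm:=\big\{(M,\tau,F)\ \big|\ \PP\big(E^\pm(M\mp\eta I,\tau,F)\big)>0\text{ for all }\eta>0\big\}.
\]
\end{Def}

Adding an affine function with integer coefficients to a wave gives a wave. Hence we may place each coefficient of $\ell$ in any prescribed closed interval of length one. The next lemma shows in particular that the sets $E^\pm(M,\tau,F)$ are closed, hence measurable.

\begin{Lem}\label{lem:cpt}
Let $g_j\in E^+_{n_j}(M_j,\tau_j,F_j)$, where $n_j\to\infty$ and $n_j=\infty$ is allowed. If $(g_j,M_j,\tau_j,F_j)\to(g,M,\tau,F)$, then $g\in E^+(M,\tau,F)$.
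\end{Lem}

\begin{proof}
Take $U_j,\ell_j,v_j$ as in Definition \ref{def:E}, with the coefficients of $\ell_j$ in $[0,1]$. By Lemmas \ref{lem:wave} and \ref{lem:growth}(a), for each $y$ the functions $v_j(y,\cdot)$ and $\partial_tU_j(y,\cdot)$ are bounded on $\R$, uniformly for large $j$. Along a subsequence, $\ell_j$ converges and $U_j$ converges locally uniformly to a solution $U$ of \eqref{cell} for which \eqref{touch} holds. If $\tau\ne0$, then $U$ is a wave. If $\tau=0$, then each $U(y,\cdot)$ is monotone and bounded. In that case $\lim_{t\to\infty}U(\cdot,t)$ is a $(0,F)$-wave, and it still satisfies \eqref{touch}.
\end{proof}

Next we pass from waves in large boxes, for a single medium, to waves on the whole lattice. Put $L(M,\tau,F):=|\tau-F-\tr M|+B+2d$.

\begin{Lem}\label{lem:box}
Let $g$ be generic and $a>0$. Suppose that for infinitely many $n$ there is a $(\tau,F)$-wave $U_n$ in $Q_n$ such that $U_n(\cdot,0)-q_M$ satisfies \eqref{gap}. Then
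\[
\PP\big(E^+(M,\tau,F)\big)\ge\Big(\frac{a}{2dL(M,\tau,F)}\Big)^d.
\]
\end{Lem}

\begin{proof}
Write $L=L(M,\tau,F)$, $E_r=E_r^+(M,\tau,F)$, and
\[
\Phi_n(y):=\inf_{t\in\R}\big(U_n(y,t)-\tau t\big)-q_M(y).
\]
By Lemma \ref{lem:wave}, $0\le U_n-\tau t-q_M-\Phi_n\le1$. Thus $\Delta\Phi_n\le L$, and $\Phi_n$ satisfies \eqref{gap} with $a-n^{-2}$ in place of $a$. Lemma \ref{lem:ABP} gives at least $(1-o(1))(an/(dL))^d$ contact points.

Fix $r\in\mathbb N$. All but $O(n^{d-1})$ of these points $y$ satisfy $y+Q_r\subset Q_n$. Since $q_M(y+\cdot)-q_M$ is affine, the wave $U_n(y+\cdot,\cdot)$ then shows that $T_yg\in E_r$. As $g$ is generic and $|Q_n|\le(2n)^d$, the closure of $E_r$ has probability at least $(a/(2dL))^d$. These closures decrease with $r$, and by Lemma \ref{lem:cpt} their intersection is $E^+(M,\tau,F)$.
\end{proof}

\begin{Lem}\label{lem:S}
The sets $\cS^\pm$ are closed. Moreover, the following hold if $(M,\tau,F)\in\cS^+$, and the symmetric statements hold for $\cS^-$.
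\begin{enumerate}
\item[(a)] If $\eta>0$ and $N\le M-\eta I$, then
\[
\PP\big(E^+(N,\tau,F)\big)\ge\Big(\frac{\eta}{16dL(N,\tau,F)}\Big)^d.
\]
\item[(b)] If $N<M$, then almost surely there is a $(\tau,F)$-wave $U$ in $\Z^d$ such that $U-\tau t-q_N$ is bounded below.
\item[(c)] $F\le\tau-\tr M+\beta(\tau)$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) Choose a generic $g\in E^+(M-\frac\eta2I,\tau,F)$, with corresponding $U$ and $\ell$. Then $U(y,0)-q_N(y)\ge\frac\eta4|y|^2+\ell(y)$. So \eqref{gap} holds with $a=\eta/8$ for large $n$, and Lemma \ref{lem:box} applies.

(b) Take $N<N'<M$. By (a) and ergodicity, almost every $g$ has a translate in $E^+(N',\tau,F)$. Translating the wave back, we find that $U-\tau t-q_{N'}$ is bounded below by an affine function of $y$. This gives (b).

(c) Let $N<M$, and take a wave from (b) for a matrix strictly between $N$ and $M$. Then $\overline U-q_N$ attains its minimum. At a minimum point, $\tr N\le\Delta\overline U\le\tau-F+\beta(\tau)$. Now let $N\to M$.

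To prove closedness, let $\cS^+\ni(M_j,\tau_j,F_j)\to(M,\tau,F)$ and $\eta>0$. By (a), the events $E^+(M_j-\eta I,\tau_j,F_j)$ have probability at least some $c>0$. So with probability at least $c$, the medium $g$ belongs to infinitely many of them. Every such $g$ lies in $E^+(M-\eta I,\tau,F)$ by Lemma \ref{lem:cpt}.
\end{proof}

The following two lemmas show that $\cS^+$ and $\cS^-$ are the two sides of one monotone graph.

\begin{Lem}\label{lem:cover}
$\cS^+\cup\cS^-=\Sym\times\R\times\R$.
\end{Lem}

\begin{proof}
By closedness, it suffices to consider $(M,\tau,F)$ with $\tau\ne0$. Fix a generic $g$. We first construct a wave $U_n$ in $Q_n$ which equals $q_M+\tau t$ on $\partial Q_n$. The functions
\[
\psi_\pm(y,t):=q_M(y)+\tau t\pm L(M,\tau,F)\,(dn^2-|y|^2)
\]
are a supersolution and a subsolution of this boundary value problem. Let $U^s$ be the solution for $t\ge s$ with $U^s(\cdot,s)=\psi_-(\cdot,s)$ in $Q_n$. By comparison, $\psi_-\le U^s\le\psi_+$, and as $s\to-\infty$ the functions $U^s$ increase to a solution $U_n$ defined for all $t$.

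By uniqueness, $U^{s+1/\tau}(y,t+1/\tau)=U^s(y,t)+1$. Hence $U_n(y,t+1/\tau)=U_n(y,t)+1$. If $\tau r\ge0$, then $U_n(\cdot,\cdot+r)$ is a solution which lies above $\psi_-$ and has boundary values at least $q_M+\tau t$. So it lies above every $U^s$, and thus above $U_n$. This shows $\tau\partial_tU_n\ge0$.

If $U_n(0,0)\le0$ for infinitely many $n$, then for these $n$ the function $U_n(\cdot,0)-q_{M-\eta I}$ satisfies \eqref{gap} with $a=\eta/2$. Lemma \ref{lem:box} gives $(M,\tau,F)\in\cS^+$. Otherwise, the symmetric argument gives $(M,\tau,F)\in\cS^-$.
\end{proof}

\begin{Lem}\label{lem:sep}
Let $(M,\tau,F)\in\cS^+$ and $(M',\tau',F')\in\cS^-$. If $M'<M$ and $\tau'>\tau$, then $F'>F$.
\end{Lem}

\begin{proof}
Take $M'<N'<N<M$. By Lemma \ref{lem:S}(b), some $g$ admits both a $(\tau,F)$-wave $U$ and a $(\tau',F')$-wave $V$ in $\Z^d$ with
\[
w:=V-U\le C-q_{N-N'}+(\tau'-\tau)t.
\]
Thus $w_+$ vanishes for very negative $t$, and on each half-line $t\le t_1$ it is supported on finitely many sites. If $F'\le F$, then $\partial_tw_+\le\Delta w_++\Lambda w_+$ for almost every $t$. Summing over $\Z^d$ and using Gronwall's inequality, we obtain $w_+\equiv0$. This is impossible, because $w(0,t)=(\tau'-\tau)t+O(1)$.
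\end{proof}

By Lemmas \ref{lem:S} and \ref{lem:cover}, the numbers
\[
R^+(M,\tau):=\max\{F\mid(M,\tau,F)\in\cS^+\},\qquad R^-(M,\tau):=\min\{F\mid(M,\tau,F)\in\cS^-\}
\]
are well defined. The function $R$ of the introduction is $R^+$.

\begin{Prop}\label{prop:R}
The functions $R^\pm$ have the following properties.
\begin{enumerate}
\item[(a)] $R^-\le R^+$ and $|R^\pm(M,\tau)-\tau+\tr M|\le\beta(\tau)$.
\item[(b)] $R^-(M',\tau')>R^+(M,\tau)$ if $M'<M$ and $\tau'>\tau$.
\item[(c)] $R^+$ is upper semicontinuous and $R^-=(R^+)_*$. Both are nonincreasing in $M$ and nondecreasing in $\tau$. In particular, $c^\pm=R^\pm(\cdot,0)$.
\item[(d)] $R^\pm(M+N,\tau)=R^\pm(M,\tau)-\tr N$ for every $N\in\Sym$ with integer entries.
\item[(e)] $c^-(M)\le-\tr M\le c^+(M)$.
\end{enumerate}
\end{Prop}

\begin{proof}
Part (a) follows from Lemmas \ref{lem:S}(c) and \ref{lem:cover}, and (b) is Lemma \ref{lem:sep}.

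Since $\cS^\pm$ are closed, $R^+$ is upper and $R^-$ is lower semicontinuous. Combining this with (a) and (b), we get
\[
R^+(M,\tau)=\lim_{\eta\downarrow0}R^-(M-\eta I,\tau+\eta),\qquad R^-(M,\tau)=\lim_{\eta\downarrow0}R^+(M+\eta I,\tau-\eta).
\]
These formulas and (b) imply (c).

For (d), the polynomial $q_N(y)+\frac12\sum_iN_{ii}y_i$ is integer valued on $\Z^d$. Adding it to a $(\tau,F)$-wave produces a $(\tau,F-\tr N)$-wave.

For (e), fix a generic $g$ and put $V(y,r):=-\int_0^rg(y,s)\,ds$, so that $|V|\le\Lambda$. Among the functions vanishing outside $Q_n$, let $w_n$ minimize
\[
\frac12\sum_{\text{edges}}|\nabla w|^2+\sum_{y\in Q_n}V\big(y,q_M(y)+w(y)\big).
\]
Then $q_M+w_n$ is a $(0,-\tr M)$-wave in $Q_n$. Comparison with $w=0$ and the Poincar\'e inequality give $\sum w_n^2\le Cn^{d+2}$. So $|w_n(y)|\le Cn$ at some site with $|y|\le n/2$. For every $\eta>0$ and large $n$, both functions $\pm w_n+\frac\eta2|y|^2$ therefore satisfy \eqref{gap} with $a=\eta/4$. By Lemma \ref{lem:box} and its symmetric version, $(M,0,-\tr M)\in\cS^+\cap\cS^-$.
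\end{proof}

Property (b) requires a gap between the velocities, which is lost when $\mu=0$. The next lemma replaces it.

\begin{Lem}\label{lem:strict}
If $M'<M$, then $c^+(M')>c^+(M)$ and $c^-(M')>c^-(M)$.
\end{Lem}

\begin{proof}
By \eqref{sym}, it suffices to treat $c^+$. Suppose that $c^+(M')\le c^+(M)=:F$. Put $\tau_j:=1/j$ and $F_j:=R^-(M',\tau_j)$. Then $F_j$ is bounded, and $\limsup_jF_j\le F$ by Proposition \ref{prop:R}(a),(c).

Take $M'<N'<N<M$. By Lemma \ref{lem:S}(a), the probabilities of $E^-(N',\tau_j,F_j)$ are bounded away from zero. Using also Lemma \ref{lem:S}(b), we find a medium $g$ which lies in infinitely many of these events and admits a $(0,F)$-wave $U\ge q_N-C$. Along a subsequence, we thus have $(\tau_j,F_j)$-waves $V_j$ for this $g$ with
\[
V_j(y,t)\le q_{N'}(y)+\tau_jt+C(1+|y|),\qquad V_j(0,t)\ge\tau_jt-1,
\]
where $C$ is independent of $j$.

By the first bound, $V_j<U$ everywhere for very negative $t$, and on each half-line $t\le t_1$ contact can occur at only finitely many sites. By the second bound, there is a first contact time $t_j$, and $\tau_jt_j\le|U(0)|+1$. The function $w_j:=U-V_j(\cdot,t_j)$ is nonnegative, vanishes at some site $y_j$, and satisfies
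\begin{equation}\label{wj}
w_j(y)\ge q_{N-N'}(y)-C(1+|y|).
\end{equation}
So $y_j$ is bounded, and we may assume that it is constant. Since $\partial_tV_j\ge0$, we have
\[
\Delta w_j\le\Lambda w_j+(F_j-F)_+ .
\]
Applying Lemma \ref{lem:growth}(a) repeatedly, starting from $y_j$, we see that $w_j(y)\to0$ for every $y$. This contradicts \eqref{wj}.
\end{proof}

\section{Comparison principle}

By Proposition \ref{prop:R}, for $\mu>0$ we have $G_*(M,a)=R^-(M,\mu a)$ and $G^*(M,a)=R^+(M,\mu a)$. For $\mu=0$ we have
\begin{equation}\label{env}
G_*(M,a)=\begin{cases}(c^+)_*(M)&a>0,\\ c^-(M)&a\le0,\end{cases}
\qquad
G^*(M,a)=\begin{cases}c^+(M)&a\ge0,\\ (c^-)^*(M)&a<0.\end{cases}
\end{equation}

\begin{Lem}\label{lem:unif}
For every $\eta>0$ there is $\gamma>0$ such that
\[
G_*(M',a')\ge G^*(M,a)+\gamma\qquad\text{whenever } M'\le M-\eta I,\ a'\ge a+\eta.
\]
\end{Lem}

\begin{proof}
Let $\mu>0$ and put $\tau=\mu a$. By monotonicity, $G_*(M',a')-G^*(M,a)$ is at least
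\[
R^-(M-\eta I,\tau+\mu\eta)-R^+(M,\tau).
\]
By Proposition \ref{prop:R}, this function of $(M,\tau)$ is positive, lower semicontinuous, and periodic in $M$. It exceeds $d\eta$ for large $|\tau|$, because $\beta(\tau)\to0$ as $|\tau|\to\infty$. Hence its infimum is positive.

Let $\mu=0$. Either $a'>0$ or $a<0$. By \eqref{env}, the difference is then bounded below by
\[
(c^+)_*(M-\eta I)-c^+(M)\qquad\text{or}\qquad c^-(M-\eta I)-(c^-)^*(M),
\]
respectively. Both functions are lower semicontinuous and periodic. They are positive by Lemma \ref{lem:strict}, since $(c^+)_*(M-\eta I)\ge c^+(M-\frac\eta2I)$ and $(c^-)^*(M)\le c^-(M-\frac\eta2I)$.
\end{proof}

\begin{Prop}\label{prop:comp}
Let $t_*\in\R$, and let $u$ and $v$ be a subsolution and a supersolution in $\Omega\times(t_*,\infty)$. If $u\le u_0\le v$ on $(\partial\Omega\times\R)\cup(\oO\times(-\infty,t_*])$, then $u\le v$ on $\oO\times\R$.
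\end{Prop}

\begin{proof}
STEP 1. Suppose the conclusion fails. Take $b$ with $\Omega\subset B_b(0)$, and set
\[
P(x,t):=\eta(b^2-|x|^2)+2\eta(t-t_*)_+ .
\]
Fix $\eta>0$ so small that $m:=\sup(u-v-P)>0$. For $z\in\R^{d+1}$ and $\delta>0$, define
\[
u^\delta(z):=\max_{z'\in\oO\times\R}\Big\{u(z')-\frac{|z-z'|^2}{2\delta}\Big\},\qquad
v_\delta(z):=\min_{z'\in\oO\times\R}\Big\{v(z')+\frac{|z-z'|^2}{2\delta}\Big\}.
\]
On $\oO\times\R$ these functions are bounded and Lipschitz, and the optimal $z'$ satisfy $|z-z'|\le C\sqrt\delta$.

Let $w_\delta:=u^\delta-v_\delta-P$ on $\oO\times\R$, so that $\sup w_\delta\ge m$. For small $\delta$, we have $w_\delta\le m/2$ when $t\le t_*-1$, by the uniform continuity of $u_0$. The same holds when $t\ge T_1$, with $T_1$ independent of $\delta$. So $w_\delta$ attains its maximum at a point $\hat z_\delta$. By semicontinuity, $u-v\ge m$ at every limit point of $\hat z_\delta$ as $\delta\to0$. Hence, for small $\delta$, the points $\hat z_\delta$ lie in a fixed compact subset of $\Omega\times(t_*,\infty)$.

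\medskip
STEP 2. Let $z$ be a point near $\hat z_\delta$ at which $u^\delta$ is twice differentiable, and let $z'$ be a corresponding maximizer. Then
\[
u(z'+\zeta)-u(z')\le u^\delta(z+\zeta)-u^\delta(z)\qquad\text{if }z'+\zeta\in\oO\times\R.
\]
Small $\zeta$ show that the second order jet of $u^\delta$ at $z$ is a superjet of $u$ at $z'$. It is therefore the jet of a $C^2$ test function (see \cite[Section 2]{CIL}). The choice $\zeta=(0,-s)$ shows that $K[u^\delta](z)\le K[u](z')$. With $\omega$ a modulus of continuity of $f$, we obtain
\begin{equation}\label{subconv}
G_*\big(D^2u^\delta(z),\partial_tu^\delta(z)\big)+K[u^\delta](z)\le f(z)+\omega(C\sqrt\delta).
\end{equation}
The symmetric inequality holds for $v_\delta$.

\medskip
STEP 3. The functions $u^\delta$ and $-v_\delta$ are semiconvex. We use Alexandrov's theorem and apply Jensen's lemma to $w_\delta-|z-\hat z_\delta|^4$ (see \cite[Theorem A.2, Lemma A.3]{CIL}). This gives points $z_j\to\hat z_\delta$ at which $u^\delta$ and $v_\delta$ are twice differentiable, with $\partial_tw_\delta(z_j)\to0$ and $D^2w_\delta(z_j)\le o(1)I$. For large $j$, at $z_j$,
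\[
D^2u^\delta\le D^2v_\delta-\eta I,\qquad\partial_tu^\delta\ge\partial_tv_\delta+\eta.
\]
By \eqref{subconv}, its counterpart for $v_\delta$, and Lemma \ref{lem:unif},
\[
\gamma+K[u^\delta-v_\delta](z_j)\le2\omega(C\sqrt\delta).
\]
The function $K[u^\delta-v_\delta]$ is continuous by dominated convergence. At $\hat z_\delta$ it equals $K[w_\delta]+K[P]$. This is nonnegative, because $\hat z_\delta$ is a global maximum point of $w_\delta$ and $P$ is nondecreasing in $t$. Thus $\gamma\le2\omega(C\sqrt\delta)$, which is false for small $\delta$.
\end{proof}

\section{Perturbed test function method}

We first fix the set of media. Consider the countably many events
\[
E^+\big(N,\tau,R^+(M,\tau)\big)\ \ (N<M),\qquad E^-\big(N,\tau,R^-(M,\tau)\big)\ \ (N>M),
\]
with $M$, $N$ and $\tau$ rational. Each has positive probability by Lemma \ref{lem:S}(a). By Proposition \ref{prop:erg}, almost every $g$ satisfies, for each of these events $E$ and every $x\in\R^d$,
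\begin{equation}\label{dense}
\mathrm{dist}\big(x,\{\ep y\mid y\in\Z^d,\ T_yg\in E\}\big)\to0\qquad\text{as }\ep\to0.
\end{equation}
Throughout this section $g$ is such a medium. For $z\in\oO\times\R$, define the half-relaxed limits
\[
u^*(z):=\limsup_{\ep\to0,\ z'\to z}u^\ep(z'),\qquad u_*(z):=\liminf_{\ep\to0,\ z'\to z}u^\ep(z'),
\]
where $z'\in\ep\Z^d\times\R$. By (A3), both equal $u_0$ for $t<0$.

\begin{Lem}\label{lem:barrier}
The functions $u^\ep$ are uniformly bounded for small $\ep$, and $u^*=u_*=0$ on $\partial\Omega\times\R$. If $\mu>0$, then also $u^*(\cdot,0)=u_*(\cdot,0)=u_0$.
\end{Lem}

\begin{proof}
Let $b(x,t)$ be continuous, nondecreasing in $t$, and $C^1$ in $t$ for $t>0$. Suppose that $b>u_0^\ep$ on $\Omega_\ep\times(-\infty,0]$, that $b\ge0$ at the exterior neighbors of $\Omega_\ep$, and that
\[
\mu_\ep\partial_tb-\Delta_\ep b>\Lambda+\|f\|_\infty\qquad\text{in }\Omega_\ep\times(0,\infty).
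\]
Then $u^\ep<b$ in $\Omega_\ep\times\R$. Indeed, at a first contact point we would have $\partial_tu^\ep\ge\partial_tb$, $\Delta_\ep u^\ep\le\Delta_\ep b$ and $K[u^\ep]\ge0$, contrary to \eqref{FK}.

Let $\delta>0$ and $\bar x\in\partial\Omega$, and take a ball with $\overline{B_r(\bar y)}\cap\oO=\{\bar x\}$. For large $C_\delta$ and small $\ep$, the function
\[
b(x):=\delta+C_\delta\big(r^{-d}-|x-\bar y|^{-d}\big)
\]
meets the conditions above. This gives a uniform upper bound and $u^*(\bar x,\cdot)\le\delta$.

If $\mu>0$, take a smooth $w$ with $|w-u_0|\le\delta$ on $\R^d$, and use $b:=w+2\delta+C_\delta t_+$ with $C_\delta$ large. This gives $u^*(\cdot,0)\le u_0+3\delta$. The lower bounds are symmetric, and $\delta$ is arbitrary.
\end{proof}

\begin{Lem}\label{lem:ptf}
The function $u^*$ is a subsolution, and $u_*$ is a supersolution, in $\Omega\times(0,\infty)$. The same holds in $\Omega\times\R$ in each of the following cases:
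\begin{enumerate}
\item[(i)] $\mu=0$, and $u_0$ is stable under $f(\cdot,0)$;
\item[(ii)] $f$ and all $u^\ep$ are independent of $t$.
\end{enumerate}
\end{Lem}

\begin{proof}
We treat $u^*$. Let $u^*-\varphi$ have a local maximum at $z_0=(x_0,t_0)$. Denote by $p_0$, $M_0$ and $a_0$ the values of $D\varphi$, $D^2\varphi$ and $\partial_t\varphi$ at $z_0$. Assume for contradiction that
\begin{equation}\label{contra}
G_*(M_0,a_0)>F_0:=f(z_0)-K[u^*](z_0)\in[-\infty,\infty).
\end{equation}

STEP 1. We choose rational matrices $M>N>M_0$, a rational number $\tau$, and numbers $\lambda_\ep\to\lambda>0$ such that, for small $\ep$,
\begin{equation}\label{choice}
F:=R^+(M,\tau)>F_0,\qquad\frac\tau\lambda<a_0,\qquad(\mu_\ep-\lambda_\ep)\tau\ge0.
\end{equation}
In every case we take $M$ close to $M_0$.
\begin{itemize}
\item If $\mu>0$, take $\lambda_\ep=\mu_\ep$ and $\tau$ slightly below $\mu a_0$.
\item If $\mu=0$ and $a_0>0$, take $\lambda_\ep=1$ and $\tau=0$.
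\item If $\mu=0$ and $a_0\le0$, take $\tau$ slightly below $0$, and then $\lambda_\ep=\lambda$ so small that $\tau/\lambda<a_0$.
\end{itemize}
In the first and third cases, $F>F_0$ follows from \eqref{contra}, since $G_*(M_0,a_0)=(R^+)_*(M_0,\mu a_0)$. In the second case it follows from $G_*(M_0,a_0)=(c^+)_*(M_0)$.

Put
\[
\psi(x,t):=u^*(z_0)+p_0\cdot(x-x_0)+q_N(x-x_0)+\frac\tau\lambda(t-t_0).
\]
Since $N>M_0$ and $\tau/\lambda<a_0$, Taylor's formula gives $r>0$ with $B_{2r}(x_0)\subset\Omega$ and
\begin{equation}\label{strictmax}
u^*<\psi\quad\text{on }\mathcal C\setminus\{z_0\},\qquad \mathcal C:=\overline{B_r(x_0)}\times[t_0-r,t_0].
\end{equation}

\medskip
STEP 2. We construct the perturbed test function. Along a sequence $\ep\to0$, take $(x_\ep,t_\ep)\to z_0$ with $u^\ep(x_\ep,t_\ep)\to u^*(z_0)$. By \eqref{dense}, there are $y_\ep\in\ep\Z^d$ with $y_\ep\to x_0$ and $T_{y_\ep/\ep}g\in E^+(N,\tau,F)$. Let $U_\ep$ and $\ell_\ep$ be as in Definition \ref{def:E} for this translate, and set
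\[
W^\ep(x,t):=\ep^2U_\ep\Big(\frac{x-y_\ep}{\ep},\frac{t-t_\ep}{\lambda_\ep\ep^2}\Big).
\]
Adding the same affine function with integer coefficients to $U_\ep$ and $\ell_\ep$, we arrange that
\begin{equation}\label{normal}
|\ep D\ell_\ep-p_0|_\infty\le\ep,\qquad0\le(u^\ep-W^\ep)(x_\ep,t_\ep)\le\ep^2.
\end{equation}
By \eqref{touch} and Lemmas \ref{lem:wave} and \ref{lem:growth}(b),
\[
0\le W^\ep(x,t)-\ep^2\ell_\ep\Big(\frac{x-y_\ep}\ep\Big)-q_N(x-y_\ep)-\frac{\tau}{\lambda_\ep}(t-t_\ep)\le C\big(\ep^2+|x-y_\ep|^2\big).
\]
Evaluating this at $(x_\ep,t_\ep)$, we get $\ep^2\ell_\ep(0)\to u^*(z_0)$. Consequently
\begin{equation}\label{Wlow}
W^\ep\ge\psi-o(1)\qquad\text{uniformly on bounded sets.}
\end{equation}
Also, $|\partial_tW^\ep|\le C$ by Lemma \ref{lem:wave}. Since $\partial_tW^\ep$ vanishes or has the sign of $\tau$, the last condition in \eqref{choice} yields
\begin{equation}\label{Wsuper}
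\mu_\ep\partial_tW^\ep\ge\lambda_\ep\partial_tW^\ep=\Delta_\ep W^\ep+g\Big(\frac x\ep,\frac{W^\ep}{\ep^2}\Big)+F.
\end{equation}

\medskip
STEP 3. Let $s_\ep$ be the first time in $[t_0-r,t_\ep]$ at which $u^\ep\ge W^\ep$ at some lattice point $\xi_\ep\in\overline{B_r(x_0)}$. It exists by \eqref{normal}. Every limit point $z$ of $(\xi_\ep,s_\ep)$ lies in $\mathcal C$, and $u^*(z)\ge\psi(z)$ by \eqref{Wlow}. From \eqref{strictmax} and \eqref{Wlow} we conclude that
\begin{equation}\label{contact}
(\xi_\ep,s_\ep)\to z_0,\qquad u^\ep(\xi_\ep,s_\ep)\to u^*(z_0).
\end{equation}
In particular $s_\ep>t_0-r$ for small $\ep$. So $u^\ep\le W^\ep$ at the lattice points of $\overline{B_r(x_0)}$ for $t_0-r\le t\le s_\ep$, with equality at $(\xi_\ep,s_\ep)$.

Suppose first that, along a subsequence, the equation in \eqref{FK} holds at time $s_\ep$. This is so if $s_\ep>0$, and it is always so in case (ii). At $(\xi_\ep,s_\ep)$ we have $\partial_tu^\ep\ge\partial_tW^\ep$ and $\Delta_\ep u^\ep\le\Delta_\ep W^\ep$, and the two substrate forces coincide. Hence \eqref{FK} and \eqref{Wsuper} give
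\[
K[u^\ep](\xi_\ep,s_\ep)\le f(\xi_\ep,s_\ep)-F.
\]
The integrand on the left is at least $-C\min\{s,1\}$. For $s\le r/2$ this follows from $u^\ep\le W^\ep$ and $|\partial_tW^\ep|\le C$, and for larger $s$ from the boundedness of $u^\ep$. By \eqref{contact} and Fatou's lemma, $K[u^*](z_0)\le f(z_0)-F$. That is, $F\le F_0$, contrary to \eqref{choice}.

It remains to consider case (i) with $s_\ep\le0$ for all small $\ep$. Then $t_0\le0$, and $u^*(z_0)=u_0(x_0)$ by \eqref{contact}. Recall that $u^*\ge u_0$ for $t\le0$, with equality for $t<0$. It follows that $a_0\le0$, that $K[u^*](z_0)=0$, and that $u_0-\varphi(\cdot,t_0)$ has a local maximum at $x_0$. By \eqref{env} and stability,
\[
G_*(M_0,a_0)=c^-(M_0)\le f(x_0,0)=F_0,
\]
contrary to \eqref{contra}.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:main}}]
By Lemmas \ref{lem:barrier} and \ref{lem:ptf}, we may apply Proposition \ref{prop:comp} to $u^*$ and $u_*$, with $t_*=0$ if $\mu>0$ and $t_*=-1$ if $\mu=0$. We get $u^*\le u_*$. Thus $u:=u^*=u_*$ is a continuous viscosity solution of \eqref{eff}, and the convergence is uniform on compact sets. Uniqueness follows from Proposition \ref{prop:comp} with $t_*=0$.
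\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:static}}]
Take $\nu=0$ and $f=f_0$. A solution $w^\ep$ of \eqref{equil} is a time-independent solution of \eqref{FK}, say with $\mu_\ep=\ep$. If $w^\ep\to u_0$, then Lemma \ref{lem:ptf}(ii), applied to test functions independent of $t$, shows that $u_0$ is stable.

Conversely, let $u_0$ be stable, and let $v^\ep$ solve \eqref{FK} with viscosity $1$ and initial datum $u_0$. This is a bounded orbit of a finite-dimensional gradient flow, so it accumulates at a solution $w^\ep$ of \eqref{equil}. Choose $T_\ep\ge1/\ep$ with $|v^\ep(\cdot,T_\ep)-w^\ep|\le\ep$. The function $v^\ep(x,T_\ep t)$ solves \eqref{FK} with $\mu_\ep=1/T_\ep\to0$. By stability and \eqref{env}, the corresponding solution of \eqref{eff} is $u(x,t)=u_0(x)$. Theorem \ref{thm:main} at $t=1$ gives $\max_{\Omega_\ep}|w^\ep-u_0|\to0$.
\end{proof}

\section{The sinusoidal substrate}

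In this section $g(y,r)=-A\sin2\pi r$, and $\PP$ is the point mass at $g$. Put
\[
D_A(r):=A(1-\sin2\pi r).
\]
This function is nonnegative and vanishes exactly on $\frac14+\Z$. A $(0,F)$-wave is a solution of
\begin{equation}\label{sine}
\Delta U=A-F-D_A(U).
\end{equation}

\begin{Lem}\label{lem:int}
Let $M\in\Sym$ and $\kappa\in\R$. Suppose that for every $N<M$ there is $Z:\Z^d\to\Z$ with $\Delta Z\le\kappa$ and $\inf(Z-q_N)>-\infty$. Then $c_A^+(M)\ge A-\kappa$.
\end{Lem}

\begin{proof}
Let $\eta>0$, and take $Z$ for $N=M-\frac\eta2I$. Then $Z+\frac14$ is a stationary supersolution of \eqref{cell} with $F=A-\kappa$. Solve \eqref{cell} in $Q_n$ with initial and boundary values $Z+\frac14$. The solution is nonincreasing in time and is bounded below by a quadratic subsolution. So it converges to a $(0,F)$-wave $U_n\le Z+\frac14$, with equality on $\partial Q_n$. For large $n$, the function $U_n-q_{M-\eta I}$ satisfies \eqref{gap} with $a=\eta/8$. By Lemma \ref{lem:box}, $(M,0,A-\kappa)\in\cS^+$.
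\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:sine}}]
Since \eqref{sym} leaves $g$ unchanged, $c_A^-(M)=-c_A^+(-M)$.

\medskip
STEP 1. We prove the bounds in (a). Proposition \ref{prop:R}(e) gives $\rho_A\ge0$. Lemma \ref{lem:int} with $Z=\lceil q_M\rceil$ and $\kappa=\tr M+2d$ gives $\rho_A\ge A-2d$. By \eqref{sine}, every $(0,F)$-wave satisfies $\Delta U\le A-F$. The proof of Lemma \ref{lem:S}(c) therefore gives $\rho_A\le A$. Lemma \ref{lem:int} with $Z=0$ shows that $\rho_A(0)=A$. By Proposition \ref{prop:R}(d), $\rho_A=A$ at every integer matrix.

\medskip
STEP 2. Conversely, assume $\rho_A(M)=A$, so that $(M,0,A-\tr M)\in\cS^+$. Let $\eta>0$. By Lemma \ref{lem:S}(b), there is a $(0,A-\tr M)$-wave $U_\eta$ such that $U_\eta-q_{M-\eta I}$ attains its minimum. We translate a minimum point to the origin, which is allowed because $g$ does not depend on $y$. Then, for some affine $\ell_\eta$, the function $v_\eta:=U_\eta-q_{M-\eta I}-\ell_\eta$ satisfies
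\[
v_\eta\ge0,\qquad v_\eta(0)=0,\qquad\Delta v_\eta=d\eta-D_A(U_\eta)\le d\eta.
\]
By Lemma \ref{lem:growth}(a), $v_\eta\to0$ pointwise as $\eta\to0$. The equation then gives $D_A(U_\eta)\to0$ pointwise, so that $\mathrm{dist}(U_\eta(y),\frac14+\Z)\to0$ for each $y$. On the other hand, $v_\eta\to0$ implies
\[
U_\eta(e_i+e_j)-U_\eta(e_i)-U_\eta(e_j)+U_\eta(0)\to M_{ij}.
\]
Hence every $M_{ij}$ is an integer, and (a) is proved.

\medskip
STEP 3. We prove (b). The maximum in the statement exists, since
\[
\{M\mid\tr M\le-2d\}\subset\mathcal I\subset\{M\mid\tr M\le0\}.
\]
The first inclusion follows by taking $Z=\lceil q_M\rceil$, and the second as in Lemma \ref{lem:S}(c). By Proposition \ref{prop:R}(d), we may assume that the maximum is $0$. Then $M\in\mathcal I$, and $c_A^+(M)\ge A$ by Lemma \ref{lem:int}.

Suppose that $c_A^+(M)\ge A+\delta$ for some $\delta>0$ along a sequence $A\to\infty$. Let $N<M$. By Lemma \ref{lem:S}(a), $g\in E^+(N,0,c_A^+(M))$. So there are functions $U_A$, and affine functions $\ell_A$ with coefficients in $[0,1]$, such that
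\[
U_A\ge q_N+\ell_A,\qquad U_A(0)\le2,\qquad\Delta U_A\le-\delta-D_A(U_A).
\]
By Lemma \ref{lem:growth}(a), $U_A(y)$ is bounded for each $y$, uniformly in $A$. The last inequality shows that $D_A(U_A(y))$ is bounded as well. Along a subsequence, $U_A$ therefore converges pointwise to $Z+\frac14$, where $Z$ is integer valued and $Z-q_N$ is bounded below by an affine function.

We have $\Delta Z\le-\delta$, and hence $\Delta Z\le-1$. Thus $Z+\frac12y_1(y_1+1)$ is integer valued and superharmonic. Since $N<M$ was arbitrary, $M+e_1\otimes e_1\in\mathcal I$. This contradicts the normalization of the maximum.
\end{proof}

\end{document}
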